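\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\pf}{{\mathsf p}}
\newcommand{\pe}{{\mathsf e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Central charges below $3/2$]
{The central charges of unitary rational vertex operator algebras below $3/2$}
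\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $c_0<3/2$, only finitely many numbers in $(1,c_0]$ are shown to be
central charges of unitary strongly rational vertex operator algebras. Thus the
Virasoro discrete series is followed by a second discrete series, which
contains the parafermion central charges of levels $5,\dots,9$ and converges
to $3/2$.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Friedan, Qiu and Shenker \cite{FQS}, the central charge of a
unitary vertex operator algebra is either at least $1$ or one of the numbers
$c_m=1-6/m(m+1)$, $m\ge2$. All the $c_m$ are realized by cosets \cite{GKO}, and
the theories with $c<1$ are classified \cite{KL1}. For $c>1$ the Virasoro
algebra gives no restriction. Here cosets supply most of the known rational
theories. The basic examples are the parafermion vertex operator algebras, of
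central charge $2(k-1)/(k+2)$. Dong, Lam, Wang and Yamada \cite{DLWY} found
their generators, and the rationality expected there was proved in
\cite{ALY,DR}.

Much less is known in the converse direction, that is, about which central
charges a rational theory can have. The case $c=1$ was treated recently (see
\cite{EL} and the account in \cite[Section 1]{WHL}). The smallest known value
above $1$ is the parafermion value $8/7$, and a catalog of the known theories
with $1<c<3/2$ is given in \cite{BLLT}. It is conjectured that some interval
above $1$ contains no theory (see \cite{KPV}). The constraints found so far are
numerical and depend on the spectral gap \cite{BFLT,BLLT,KPV,Na}, or they
assume that there are few irreducible modules \cite{WHL}.

In this paper we will prove that \emph{for every $c_0<3/2$ there are only
finitely many central charges of unitary strongly rational vertex operator
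algebras in $(1,c_0]$} (Theorem \ref{main}). Nothing is assumed about
generators, the number of modules or the conformal weights. The bound $3/2$ is
sharp, since the tensor products of Virasoro algebras
$L(1/2,0)\otimes L(c_m,0)$ have central charges tending to $3/2$. Hence the
central charges in $(1,3/2)$ form an increasing sequence with limit $3/2$.

The main difficulty is that a sequence of vertex operator algebras may have
more and more modules of small conformal weight, as the $L(c_m,0)$ do. Such a
degeneration is expected to produce a free boson in the limit
\cite{KS,RW,OW}. We construct this boson, allowing it a background charge, and
apply \cite{FQS} to its commutant. For $c<3/2$ the Virasoro algebra of this
Heisenberg coset must vanish, and the degeneration cannot occur below the
weight $(c-1)/24$. This part uses conformal nets and does not need rationality.
To pass from a vertex operator algebra to a net we rely on the main theorem of
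the preprint \cite{OAI}, which is recalled in Section \ref{Sect:B}.

Section \ref{Sect:B} introduces the two-dimensional net $\B$ and limits of such
nets. In Section \ref{Sect:N} we extract from a limit a chiral net $\N$, which
need not have a vacuum vector. Section \ref{Sect:coset} deals with the
Heisenberg algebra in $\N$ and its coset. In Section \ref{Sect:low} we bound the
number of states of low energy. In Section \ref{Sect:char} this bound is
combined with the congruence property of characters to finish the proof.

\section{The net $\B$ and its limits}\label{Sect:B}

Inner products are linear in the second variable. We use standard forms
$(\M,\cH,J,\cP)$ of von Neumann algebras \cite{Ha}. Vectors in $\cP$ are called
positive and vectors fixed by $J$ real. A normal state has a unique positive
representative, and the square of the distance between two representatives is
at most the distance between the states. Orthogonal positive vectors generate
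orthogonal $\M$-modules. A real vector is a difference $\xi=\xi_+-\xi_-$ of
orthogonal positive vectors. The vector $|\xi|=\xi_++\xi_-$ defines the same
functional on $\M$ as $\xi$, and
\begin{equation}\label{eq:abs}
\la\xi,S\xi\ra\le\la|\xi|,S|\xi|\ra\qquad\text{if }S\cP\subset\cP.
\end{equation}
We call a bounded operator \emph{$2$-positive} if, acting entrywise, it
preserves the cone of the standard form of $M_2(\M)$. An example is $AJAJ$ for
$A\in\M$.

In a unitary positive energy representation of the Virasoro algebra, set
$T(f)=\sum\hat f_nL_n$ for a real smooth function
$f=\sum\hat f_ne^{in\theta}$. This operator is essentially self-adjoint on
$C^\infty(L_0)$ \cite{GW}. If $f\ge0$, it has a lower bound $-C_fc$ with $C_f$
depending only on $f$ \cite{FH}. Set
\[
P=T(1+\cos\theta),\qquad K=T(1-\cos\theta),\qquad
\Lambda(e^s)=e^{isT(\sin\theta)}.
\]
In the coordinate $x=\tan(\theta/2)$, the operator $P\ge0$ generates
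translations, $K\ge0$ generates the flow of $x^2\partial_x$, and $\Lambda(\ep)$
is the dilation by $\ep$. We need three standard facts.

\begin{itemize}
\item[(BA)] If a unitary group with generator bounded below normalizes a von
Neumann algebra, then its action is implemented by a unitary group in that
algebra. There is a canonical choice, with minimal nonnegative generator, which
depends only on the algebra and the action \cite{Bo,Ar}. In particular, the
action on an abelian algebra is trivial.
\item[(RS)] Let $\xi$ be an eigenvector for the rotations and $\mathcal A$ a
unital $*$-algebra of bounded operators. The closed subspace generated from
$\xi$ by the small rotates of $\mathcal A$ is invariant under all rotates. This
is the Reeh--Schlieder argument. If $\mathcal A$ contains the $e^{iT(f)}$ with
$f$ supported in some interval, then the von Neumann algebra generated by all
rotates contains every $e^{iT(f)}$, and so every M\"obius transform of
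$\mathcal A$.
\item[(M)] A vector fixed by the dilations is M\"obius invariant (Mautner's
lemma).
\end{itemize}

A \emph{diamond} in the cylinder $\R^2/\Z(2\pi,-2\pi)$ is a product
$O=(a,b)\times(\bar a,\bar b)$ of intervals shorter than $2\pi$. Its causal
complement is $O'=(b,a+2\pi)\times(\bar b-2\pi,\bar a)$. Two diamonds are
\emph{separated} if the closure of one lies in the causal complement of the
other. A bar refers to the second coordinate. Set
\[
W=(0,\pi)\times(-\pi,0)=\{x>0>\bar x\},\qquad D=\{|x|,|\bar x|<1\},
\]
and $Y(\ep)=\Lambda(\ep)\bar\Lambda(1/\ep)$. By a \emph{full net} of central
charge $c$ we mean a local conformal net $O\mapsto\B(O)$ as in
\cite[Section 2]{KL2} with the following properties.

\begin{itemize}
\item[(B1)] The Hilbert space $\cH$ carries commuting unitary positive energy
representations $L_n$, $\bar L_n$ of central charge $c$. The spectrum of
$L_0-\bar L_0$ is integral, and $H=L_0+\bar L_0$ has compact resolvent and
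kernel $\C\Omega$.
\item[(B2)] The unitary $e^{iT(f)}$ acts on the net by the flow of $f$. It
belongs to $\B(I\times\bar I)$ if $f$ is supported in $I$. The same holds for
$\bar T$.
\item[(B3)] $\B(O')=\B(O)'$. The vector $\Omega$ is cyclic and separating for
$\B(W)$, and the modular objects satisfy $\Delta^{it}=Y(e^{-2\pi t})$ and
$JT(f)J=T(f(-\,\cdot))$, and likewise for $\bar T$.
\item[(B4)] For separated diamonds, multiplication extends to an isomorphism
$\B(O_1)\bar\otimes\B(O_2)\cong\B(O_1)\vee\B(O_2)$.
\end{itemize}

Let $V$ be a unitary vertex operator algebra which is \emph{strongly rational},
that is, simple, self-dual, of CFT type, rational and $C_2$-cofinite. Let
$M^0=V,M^1,\dots$ be its irreducible modules. By the main theorem of
\cite{OAI}, $V$ generates a completely rational conformal net, the $M^i$ are
unitary, and completion gives a braided tensor equivalence between $V$-modules
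and finite index representations of the net. The Longo--Rehren extension
\cite[Proposition 4.10]{LR} of two copies of this net is then a full net on the
completion of
\begin{equation}\label{eq:LR}
\textstyle\bigoplus_iM^i\otimes(M^i)'.
\end{equation}
See \cite[Section 2]{KL2} for (B2) and (B3). The split property (B4) passes to
extensions of finite index \cite{Lo}.

We use the standard form of $\B(W)$ given by $\Omega$. Let
$\delta_t=\Ad\exp(itT(\cos\theta)-it\bar T(\cos\theta))$. As $t\to\infty$, this
flow shrinks $W$ to the point $(\pi/2,-\pi/2)$. The identity in the next lemma
is a form of one in \cite{BDL}.

\begin{lem}\label{lem:pos}
For $t\ge0$, the operators $e^{-tP}$, $e^{-tK}$, $e^{-tL_0}$ and their barred
versions are $2$-positive. Moreover,
$e^{-tH}\Delta^{1/4}A\Omega=\Delta^{1/4}\delta_t(A)\Omega$ for $A\in\B(W)$.
\end{lem}

\begin{proof}
Each of $e^{itP}$, $e^{-itK}$, $e^{-it\bar P}$, $e^{it\bar K}$ conjugates
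$\B(W)$ into itself. Continuing the relation
$\Delta^{is}e^{itP}\Delta^{-is}=\exp(ite^{-2\pi s}P)$ to $s=-i/4$, we obtain
$e^{-tP}\Delta^{1/4}A\Omega=\Delta^{1/4}e^{itP}A\Omega$. The other three cases
are alike. The matrix cone is the closure of the set of
$[\Delta^{1/4}A_{jk}\Omega]$ with $[A_{jk}]\ge0$, so these four semigroups are
$2$-positive. Since $L_0=(P+K)/2$ and $T(\cos\theta)=(P-K)/2$, the rest follows
from the Trotter formula.
\end{proof}

The next lemma uses the analyticity criterion of Longo and Witten \cite{LW}.

\begin{lem}\label{lem:hol}
Let $A\in\B(D)$ be self-adjoint, and let $\xi$ lie in the spectral subspace
$P\le E$, $\bar P\le\bar E$. For $\ep>0$ set
\[
G(\ep)=\la\xi,Y(\ep)AY(\ep)^*\xi\ra,\qquad
G(-\ep)=\la\xi,JY(\ep)AY(\ep)^*J\xi\ra.
\]
Then $G$ extends holomorphically to $\C\setminus\{0\}$, and
\[
|G(\ep)|\le\|A\|\|\xi\|^2\exp\big(2E|\im\ep|+2\bar E|\im\ep^{-1}|\big).
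\]
\end{lem}

\begin{proof}
Let $U(\ep)=e^{i(\ep P-\bar P/\ep)}$, $U=U(1)$ and $X=UAU$. For $B\in\B(W)$ we
have $XB\Omega=(UAU^{-1})(U^2BU^{-2})\Omega$, and the two factors are commuting
elements of $\B(W)$. Hence $X$ commutes with the Tomita operator, that is,
$\Delta^{1/2}X\supset JXJ\Delta^{1/2}$. By the three lines theorem,
$X(\ep)=Y(\ep)XY(\ep)^*$ extends holomorphically to the upper half plane, with
norm at most $\|A\|$ and boundary values $X(-\ep)=JX(\ep)J$. The function
$\la\xi,U(\ep)^{-1}X(\ep)U(\ep)^{-1}\xi\ra$ continues $G$ to the upper half
plane and satisfies the bound. Since $G$ is real on $\R\setminus\{0\}$, Schwarz
reflection completes the proof.
\end{proof}

From here to the end of Section \ref{Sect:low}, $\B_n$ is a sequence of full
nets whose central charges converge to $c$. Limits in $n$ are taken along a
free ultrafilter. On the ultraproduct of the Hilbert spaces, let $\M(O)$ be the
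von Neumann algebra generated by the bounded sequences from $\B_n(O)$. By
Raynaud's theorem \cite{Ra} (see also \cite[Section 3]{AH}), the ultraproducts
$J$ and $\cP$ of the conjugations and the cones give a standard form of
$\M=\M(W)$. Hence $\M(O')=\M(O)'$. An ultraproduct of $2$-positive contractions
is $2$-positive.

Let $\pf$ be the strong limit, as $t\downarrow0$, of the ultraproduct of the
$e^{-tH_n}$. It is a $2$-positive projection. Its range $\cH^f$ is the closure
of the sequences of bounded energy. The energy bounds for $T(f)$ and
$e^{iT(f)}$ in \cite{GW,TL} are uniform in $n$. Thus $\cH^f$ carries commuting
unitary positive energy representations $L_m$, $\bar L_m$ of central charge
$c$, and the ultraproduct of the $e^{iT_n(f)}$ commutes with $\pf$ and
restricts to $e^{iT(f)}$. By Kaplansky's and Montel's theorems, Lemma
\ref{lem:hol} remains true for $A\in\M(D)$ and $\xi\in\cH^f$.

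We call $\pf X\pf$ the \emph{compression} of $X$. If a bounded sequence $X$ is
averaged smoothly over small rotations, the result has bounded commutators with
the $H_n$, and so commutes with $\pf$. The restrictions of these averages to
$\cH^f$ converge strongly to $\pf X\pf$. Hence compressions of sequences
localized in separated regions commute.

Let $\cH^0\subset\cH^f$ be the closed subspace generated from $\Omega$ by the
compressions of all the $\M(O)$. Let $s_O\in\M(O)$ be the support of the state
given by $\Omega$.

\begin{lem}\label{lem:supp}
For every $O$, the operator $s_O\pf=\pf s_O$ is the projection onto $\cH^0$.
\end{lem}

\begin{proof}
The range of $s_O$ is the closure of $\M(O')\Omega$, and $\pf$ maps it into
$\cH^0$. It also contains $\cH^0$. To see this, apply (RS) to the operators
which commute with $\pf$ and are localized in a smaller diamond inside $O'$.
\end{proof}

Lemmas \ref{lem:pos} and \ref{lem:supp} hold with the same proofs for the
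algebras $\B_n(O_1)\bar\otimes\B_n(O_2)$ on $\cH_n\otimes\cH_n$, where there
are four commuting Virasoro algebras.

\section{The chiral net $\N$}\label{Sect:N}

For $0\le h<1$, let
$C_h=\{\psi\in\cP\cap\cH^f\,|\,\bar L_0\psi=h\psi\}$. From now on intervals of
the circle are written in the coordinate $x$.

\begin{thm}\label{chiral}
Any finite subset of $C_h$ lies in a closed subspace $\K\subset\cH^f$ which is
invariant under $J$ and the $e^{iT(f)}$, and which carries von Neumann algebras
$\N(I)$, indexed by the intervals of the circle, with the following properties.

\textup{(N1)} The spectrum of $L_0$ on $\K$ lies in $h+\Z_{\ge0}$. The net $\N$
is isotone and M\"obius covariant, $\N(I')=\N(I)'$, and $e^{iT(f)}\in\N(I)$ if
$f$ is supported in $I$.

\textup{(N2)} $(\N(0,\infty),\K,J,\cP\cap\K)$ is a standard form, whose cone is
preserved by $\Lambda(\ep)$ and $e^{-tL_0}$.

\textup{(N3)} For a self-adjoint $A\in\N(-1,1)$ and $\ep>0$, set
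$A(\ep)=\Lambda(\ep)A\Lambda(\ep)^*$ and $A(-\ep)=JA(\ep)J$. If $\xi\in\K$ lies
in the spectral subspace $P\le E$, then $\la\xi,A(\ep)\xi\ra$ extends to an
entire function of $\ep$ bounded by $\|A\|\|\xi\|^2e^{2E|\im\ep|}$.
\end{thm}

\begin{proof}
Let $\psi_0$ be the sum of the given vectors. The operator
$S=\pf e^{h-\bar L_0}$ is nonnegative and $2$-positive, and $C_h$ is the set of
its positive fixed vectors. Consider the operators $e^{-P}$, $e^{-K}$ and
$AJAJ$, where $A=1+\lambda e^{iT(f)}$, $\lambda^4=1$, and $f$ runs through a
countable dense set of test functions on $0<\theta<\pi$. They preserve $\cP$
and commute with $S$. Enumerate the monoid they generate as $G_1,G_2,\dots$,
and put $\psi=\sum\alpha_jG_j\psi_0\in C_h$ with sufficiently small
$\alpha_j>0$.

Let $s\in\M$ be the support of $\psi$ and $\cH_\psi$ the range of $sJsJ$. Then
$s\M s$ is in standard form on $\cH_\psi$, with cyclic and separating vector
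$\psi$. The map $A\mapsto\Delta_\psi^{1/4}A\psi$ is a complete order
isomorphism of $s\M s$ onto the span of $\{\zeta\,|\,0\le\zeta\le\psi\}$. As in
\cite{Ci}, the formula
\[
S\Delta_\psi^{1/4}A\psi=\Delta_\psi^{1/4}\phi(A)\psi
\]
defines a unital $2$-positive map $\phi$ of $s\M s$ which preserves the state
of $\psi$. The powers of $S$ are bounded on each of these vectors, so $S\le1$
on $\cH_\psi$ by the spectral theorem. Let $\K$ be the space of fixed vectors
of $S$ in $\cH_\psi$, and $\pe$ the projection onto $\K$.

The powers $\phi^k$ converge pointwise weakly to an idempotent $2$-positive map
$\mathsf E$, which corresponds to $\pe$. If $\mathsf E(A)=A$, then
$\mathsf E(A^*A)-A^*A$ is nonnegative and has expectation $0$ in $\psi$, so it
vanishes. Thus $\mathsf E$ is a conditional expectation onto a von Neumann
subalgebra. By Takesaki's theorem \cite{Ta}, this subalgebra is invariant under
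the modular group, commutes with $\pe$, and is in standard form on $\K$ with
conjugation $J$ and cone $\cP\cap\K$. Its restriction to $\K$ is $\pe\M\pe$.

Each $G_j\psi$ is a sum of vectors dominated by multiples of $\psi$, so it lies
in $\cH_\psi$. If $\zeta\in\K$ and $0\le\zeta\le\psi$, then
$0\le G_j\zeta\le G_j\psi$, and hence $G_j\zeta\in\K$. Such $\zeta$ span a
dense subspace of $\K$, so $G_j\K\subset\K$. Therefore $\K$ reduces $P$ and
$K$, and is M\"obius invariant. Since $\sum_\lambda\bar\lambda AJAJ=4e^{iT(f)}$,
it is invariant under the chosen $e^{iT(f)}$. By continuity and rotation it is
invariant under all of them.

Define $\N(I)=\pe\M(I\times\bar I)\pe$, where $\bar I$ has length $\pi$. This
does not depend on $\bar I$, because $\bar L_0$ is a scalar on $\K$. It is a
M\"obius transform of $\pe\M\pe$, and
$\N(0,\infty)'=J\pe\M\pe J=\N(-\infty,0)$. Now (N1) and (N2) follow.

For (N3), lift $A$ to a self-adjoint $\hat A\in\M(D)$ of the same norm which
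commutes with $\pe$. Let $\bar{\mathcal V}$ be the von Neumann algebra on
$\cH^f$ generated by the $e^{i\bar T(f)}$. We claim that
\begin{equation}\label{eq:graph}
\hat Ab\xi=bA\xi\qquad(b\in\bar{\mathcal V},\ \xi\in\K).
\end{equation}
Indeed, the graph of $\hat A$ contains the $\bar L_0$-eigenvector
$\xi\oplus A\xi$, and it is invariant under the $e^{i\bar T(f)}$ with $f$
supported in $|\bar x|>1$. So (RS) gives \eqref{eq:graph}.

Take for $b$ the spectral projection $\bar P\le\bar E$. The vectors of $\K$ are
lowest weight vectors of weight $h$ for $\bar L_0,\bar L_{\pm1}$. In such a
vector $\bar P$ has a gamma distribution depending only on $h$, or is $0$ if
$h=0$. Hence $\pe b\pe=\beta\pe$ with $\beta>0$. By \eqref{eq:graph}, the
function $G$ of Lemma \ref{lem:hol} for $\hat A$ and $b\xi$ equals
$\beta\la\xi,A(\ep)\xi\ra$. Divide by $\beta$ and let $\bar E\to0$. This gives
the bound in (N3) for $\ep\ne0$, and the singularity at $0$ is removable.
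\end{proof}

\section{The Heisenberg algebra in $\N$ and its coset}\label{Sect:coset}

We keep the notation of Theorem \ref{chiral}. Eigenvectors of $L_0$ in $\K$ are
called weight vectors. The weight spaces may have infinite dimension. Let $\cZ$
be the center of $\N(0,\infty)$, and let $z(\xi)\in\cZ$ be the central support
of a vector $\xi$.

\begin{lem}\label{lem:center}
The algebra $\cZ$ commutes with the M\"obius group and is the center of every
$\N(I)$. It contains $\bigcap_{I\ni0}\N(I)$. For a weight vector $\xi$, the
closure of $\N(I)\xi$ is $z(\xi)\K$.
\end{lem}

\begin{proof}
A self-adjoint element of $\cZ=\N(0,\infty)\cap\N(-\infty,0)$ commutes with its
translates. By (BA) it commutes with $P$, and in the same way with $K$. A
self-adjoint element of $\bigcap_{I\ni0}\N(I)$ also commutes with its
translates. So it is translation invariant and lies in $\cZ$. The last
assertion follows from (RS), because the commutant of all the $\N(I)$ is $\cZ$.
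\end{proof}

We obtain fields by shrinking bounded operators, in the spirit of \cite{FJ}.
Let $A\in\N(-1,1)$ be self-adjoint, and let $Q_E$ be the spectral projection
$P\le E$. By (N3) and Bernstein's inequality, the Taylor coefficients $A_{[j]}$
of $A(\ep)$ are Hermitian forms which satisfy
\begin{equation}\label{eq:taylor}
\Big\|Q_E\Big(A(\ep)-\sum_{j<k}\ep^jA_{[j]}\Big)Q_E\Big\|
\le C_k(E|\ep|)^k\|A\|\qquad(\ep\in\R).
\end{equation}
A vector $\xi$ in the spectral subspace $L_0\le E$, $E\ge1$, satisfies
$\|P^m\xi\|\le C_m'E^m\|\xi\|$ for all $m$. Decomposing $\xi$ along the
projections $Q_{2^lE}$, we see that the $A_{[j]}$ extend to weight vectors, and
that \eqref{eq:taylor} also holds for the spectral projections of $L_0$ with
$E\ge1$, with other constants.

The coefficient $A_{[0]}$ is the weak limit of $A(\ep)$ as $\ep\downarrow0$, so
it lies in $\cZ$. The same limit defines $A_{[0]}$ for $A\in\N(I)$ and any
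bounded interval $I$. The map $A\mapsto A_{[0]}$ is positive, is the identity
on $\cZ$, and is invariant under dilations and translations. By
\eqref{eq:taylor} it is normal on each $\N(I)$.

We call $A$ \emph{smooth} if it is self-adjoint, is localized in a compact
subinterval of $(-1,1)$, and has a norm-smooth M\"obius orbit. Then $i[K,A]$ is
smooth and $i[K,A(\ep)]=\ep\,(i[K,A])(\ep)$. Comparing coefficients, we obtain
\begin{equation}\label{eq:mob}
\tfrac12[L_1-L_{-1},A_{[k]}]=kA_{[k]},\qquad
i[K,A_{[k]}]=(i[K,A])_{[k-1]}\quad(k\ge1).
\end{equation}
Fix a smooth $A$. Put $\kappa=(i[K,A])_{[0]}\in\cZ$ and write
$A_{[1]}=\sum_na_n$, where $a_n$ lowers weights by $n$. Then $a_n^*=a_{-n}$ and
$Ja_nJ=-a_n$, and the $a_n$ commute with $\cZ$. The proof of the next lemma is
a variant of the L\"uscher--Mack argument which does not use a vacuum.

\begin{lem}\label{lem:heis}
There is a nonnegative $Z\in\cZ$ such that
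\[
[L_m,a_n]=-na_{m+n}+i\kappa m^2\delta_{m+n,0},\qquad
[a_m,a_n]=mZ\delta_{m+n,0}.
\]
\end{lem}

\begin{proof}
Let $a_n^\ep$ be the modes of
$a^\ep=(A(\ep)-A_{[0]})/\ep\in\N(-\ep,\ep)$. On the spectral subspace
$L_0\le E$, the forms $a^\ep$ are bounded by $CE$ and converge in norm to
$A_{[1]}$. In particular, if $\xi$ has weight at most $N$ and $N\ge1$, then
\begin{equation}\label{eq:growth}
\sum_{|n|\le N}\|a_n\xi\|^2\le CN^2\|\xi\|^2,\qquad
\sum_{|n|\le N}\|L_n\xi\|^2\le CN^4\|\xi\|^2,
\end{equation}
with $C$ independent of $\xi$ and $N$. The second estimate is the usual energy
bound.

If $f$ vanishes near $0$ and $\ep$ is small, then $a^\ep$ commutes with $T(f)$
and with the rotation average $a^\ep(f)=\sum\hat f_ma_m^\ep$. Let $\ep\to0$.
For weight vectors $\xi,\xi'$ and fixed $k$, we find that
$\la\xi',[L_m,a_{k-m}]\xi\ra$ and $\la\xi',[a_m,a_{k-m}]\xi\ra$ are the Fourier
coefficients of distributions supported at $0$. So they are polynomials in $m$.
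By \eqref{eq:growth} and the Cauchy--Schwarz inequality, their degrees are at
most $2$ and $1$ respectively.

The first polynomial is determined by its values at $m=0,\pm1$. These are given
by $[L_0,a_k]=-ka_k$ and \eqref{eq:mob}, and the first relation follows.

By antisymmetry, $[a_m,a_{k-m}]=(m-k/2)Z_k$ for some operators $Z_k$. Summing
over $1\le m\le N$ and letting $N\to\infty$ in \eqref{eq:growth}, we get
$\|Z_k\|\le4C$. The $Z_k$ are the modes of the first product of the local field
$\sum a_nz^{-n-1}$ with itself. By Dong's lemma, the matrix elements of
$[Z_k,Z_{l-k}]$ are polynomials in $k$. They are bounded and antisymmetric
under $k\mapsto l-k$, so they vanish. Thus for $k>0$ the operator $Z_k$ is
normal and locally nilpotent, and $Z_k=Z_{-k}=0$. This gives the second
relation with $Z=Z_0=\lim_{m\to\infty}m^{-1}a_ma_{-m}\ge0$.

Finally, choose $f,g$ supported in an interval $I$ with $\int f'g\ne0$. As a
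form on $C^\infty(L_0)$, the commutator $[a^\ep(f),a^\ep(g)]$ converges to a
nonzero multiple of $Z$. Hence $Z$ commutes with the elements of $\N(I')$ that
have smooth rotation orbits. Since $I$ is arbitrary, $Z\in\cZ$.
\end{proof}

\begin{thm}\label{nocurrent}
Assume that $1<c<3/2$, $0\le h<(c-1)/24$ and $\K\ne0$. Then $h=0$, and $\K$
contains no nonzero vector of weight $1$.
\end{thm}

\begin{proof}
We first show that $Z=0$ in Lemma \ref{lem:heis}. Otherwise there is a nonzero
projection $z\in\cZ$ such that $Z$ is invertible on $z\K$. On this subspace put
$b_n=Z^{-1/2}a_n$, $\mu=Z^{-1/2}\kappa$ and
\[
L_m'=\frac12\sum_j{:}b_jb_{m-j}{:}+i\mu m\,b_m+\frac{\mu^2}2\delta_{m,0}.
\]
The $L_m'$ form a unitary representation of the Virasoro algebra with central
element $1+12\mu^2$ (see \cite[Section 3.4]{KR}, \cite{BS}). By Lemma
\ref{lem:heis}, $L_m''=L_m-L_m'$ commutes with every $b_n$. Thus the $L_m''$
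form the coset representation, with central element $c''=c-1-12\mu^2$.

Let $\K_0$ be the lowest weight space of $z\K$ and $h_0$ its weight. It is
killed by the $L_m''$ with $m>0$. The operators $c''$ and
$L_0''=h_0-(b_0^2+\mu^2)/2$ act on it as commuting bounded self-adjoint
operators. At each point of their joint spectrum, all Gram matrices of the
Verma module are positive semidefinite. Since $c''\le c-1<1/2$, the only such
point is $(0,0)$ by \cite{FQS}. Therefore
\begin{equation}\label{eq:threshold}
h_0=(c-1)/24+b_0^2/2\qquad\text{on }\K_0.
\end{equation}

The projection onto $\K_0$ is the limit of $ze^{-t(L_0-h_0)}$, so it preserves
the cone. By \eqref{eq:abs}, $\K_0$ contains the positive and negative parts of
its real vectors. By Lemma \ref{lem:center}, orthogonal positive vectors of
$\K_0$ have orthogonal central supports. Take a nonzero positive $\psi\in\K_0$,
and consider the real vector $\zeta=ib_0\psi\in\K_0$. For a projection
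$z'\in\cZ$, the number $\la z'\psi,\zeta\ra=i\la z'\psi,b_0z'\psi\ra$ is both
real and purely imaginary, so it is $0$. With $z'=z(\zeta_\pm)$ we get
$\la\psi,\zeta_\pm\ra=0$, and hence $\zeta=z(\psi)\zeta=0$. Now
\eqref{eq:threshold} gives $h_0=(c-1)/24$. This contradicts $h_0\in h+\Z$.

So $Z=0$. For $n>0$ the operator $a_n$ is locally nilpotent and commutes with
$a_n^*$, whence $a_{\pm n}=0$. Then $[L_m,a_{-m}]=ma_0+i\kappa m^2$ shows that
$a_0=\kappa=0$. We have proved that
\begin{equation}\label{eq:vanish}
A_{[1]}=0,\qquad(i[K,A])_{[0]}=0\qquad\text{for every smooth }A.
\end{equation}

Let $\xi$ be a unit weight vector, and let $\varphi(A)=\la\xi,A_{[0]}\xi\ra$.
This state is invariant under dilations and translations. By \eqref{eq:vanish}
it is infinitesimally M\"obius invariant on all smooth elements and their
dilates. As $\varphi$ is normal on each bounded interval, its restriction to
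$\N(-1,1)$ is invariant under the one-parameter M\"obius group preserving
$(-1,1)$. A rotation by $\pi/2$ turns it into a dilation invariant normal state
of $\N(0,\infty)$. Let $\Omega'$ be its positive representative. By (N2) and
uniqueness, $\Omega'$ is dilation invariant, and by (M) it is M\"obius
invariant. Hence $h=0$. Also $z(\Omega')=z(\xi)$, since the two vectors give
the same state on $\cZ$.

Suppose that $\xi$ has weight $1$. Vectors of weight $0$ are invariant, so
$L_1\xi=0$ and $\xi$ generates an irreducible representation $\K_\xi$ of the
M\"obius group. By Lemma \ref{lem:center}, there is a smooth $A$ such that
$A\Omega'$ is not orthogonal to $\K_\xi$. By (N3), some functional
$A_{[k]}\Omega'$ is nonzero on $\K_\xi$. It is then nonzero on the weight
vectors of $\K_\xi$, which span a core for every power of $P$. Choose the
smooth element $A$ so that $k$ is minimal. Then $k\ge1$, because
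$A_{[0]}\Omega'$ is invariant. Write this functional as a formal sum
$v=\sum v_n$ of weight vectors of $\K_\xi$. By \eqref{eq:mob} and minimality,
$Kv=0$ and $(L_1-L_{-1})v=2kv$. Equivalently,
\[
(L_0-L_{-1})v=kv,\qquad(L_0-L_1)v=-kv.
\]
For the lowest nonzero component $v_n$, these equations give $n=k$ and
$L_1v_n=0$. Thus $k=1$, contrary to \eqref{eq:vanish}.
\end{proof}

\section{States of low energy in $\B$}\label{Sect:low}

\begin{thm}\label{gap}
If $1<c<3/2$, then there is $\gamma>0$ such that no $H_n$ has an eigenvalue in
$(0,\gamma)$.
\end{thm}

\begin{proof}
Otherwise, after passing to a subsequence, there are unit vectors $v_n$ with
$L_0v_n=\bar L_0v_n=h_nv_n$ and $0<h_n\to0$. The unit vector
$\xi=(L_{-1}v_n/\sqrt{2h_n})\in\cH^f$ satisfies $L_0\xi=\xi$ and
$\bar L_0\xi=0$. The projection $\lim_{t\to\infty}\pf e^{-t\bar L_0}$ preserves
$\cP$ and fixes $\xi$. So $\xi$ is a linear combination of four vectors of
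$C_0$. This contradicts Theorems \ref{chiral} and \ref{nocurrent}.
\end{proof}

The next theorem holds for every $c$. Its proof was suggested by the way in
which the Liouville property excludes expander graphs (compare \cite{Sal}).

\begin{thm}\label{sep}
Assume that no $H_n$ has an eigenvalue in $(0,\gamma)$, for some $\gamma>0$.
Then $\cH^0$ is separable.
\end{thm}

\begin{proof}
Let $\omega$ denote the vacuum state. For $t\ge1$, (B4) gives a normal state
\[
\sigma_{n,t}(A\otimes B)=\omega(\delta_t(A)B)
\]
of $\B_n(W)\bar\otimes\B_n(W')$. Let $\zeta_{n,t}\in\cH_n\otimes\cH_n$ be its
positive representative.

\emph{Step 1. If $t_n\to\infty$ and $a\in\R$ is small, then}
\begin{equation}\label{eq:inv}
\lim_n\big\|\sigma_{n,t_n}\circ(\id\otimes\Ad\Lambda(e^{-a}))
-\sigma_{n,t_n}\big\|=0,
\end{equation}
\emph{and the same holds for $\bar\Lambda$.}

Let $\ell=[\pi/4,3\pi/4]\times\{-\pi/2\}$. Choose $f\ge0$ supported in
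$\pi/4<\theta<3\pi/4$ and equal to $\sin\theta$ near $\pi/2$. Fix a diamond
$\tilde O$ which contains the closure of $W'$ and is separated from a diamond
containing $\ell$. For a diamond $O$ with closure in $\tilde O$, let $\cR(O)$
be the von Neumann algebra on $\cH^f$ generated by the compressions of bounded
sequences $X_n\in\B_n(O_n)\vee\B_n(O)$, where the $O_n$ shrink to a point of
$\ell$.

If $O_1$ and $O_2$ are separated, then $\cR(O_1)$ and $\cR(O_2)$ commute.
Indeed, two points of $\ell$, equal or not, become spacelike when one of them
is moved by arbitrarily small flows of vector fields supported near $\ell$. The
corresponding compressions then commute, and these flows act strongly
continuously on $\cH^f$.

The group $e^{iaT(f)}$ normalizes $\cR(O)$. Let $u_O(a)\in\cR(O)$ be the
canonical group given by (BA). Its elements are fixed by $\Ad e^{ibT(f)}$.
Hence $u_{O_1}$ and $u_{O_2}$ commute if $O_1\subset O_2$. Now let $g\ge0$ be
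supported near one of the four endpoints of the intervals of $O$. The flow of
$T(g)$, or of $\bar T(g)$, commutes with that of $T(f)$. It moves $O$ through a
nested family $O^b$ and conjugates $u_O$ to $u_{O^b}$. So it normalizes the
abelian algebra generated by the $u_{O^b}(a)$, and $u_{O^b}=u_O$ by (BA). It
follows that $u_O$ does not depend on $O$. Taking $O$ separated from $W'$, we
see that $u_{W'}$ commutes with $\cR(W')$. Thus $\Ad e^{iaT(f)}$ is trivial on
$\cR(W')$.

In particular, $\omega(\Ad e^{iaT(f)}(X_n)-X_n)\to0$ for all contractions
$X_n\in\delta_{t_n}(\B_n(W))\vee\B_n(W')$. For small $a$, $\Ad e^{iaT(f)}$ acts
as $\Ad\Lambda(e^a)$ on the first algebra and trivially on the second. Since
$\omega$ is M\"obius invariant, \eqref{eq:inv} follows. The other coordinate is
treated in the same way.

\emph{Step 2. The mean energy of $\zeta_{n,t}$ is bounded independently of $n$
and $t\ge1$.}

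It is enough to treat one of the four operators $L_0$. The state $\sigma_{n,t}$
extends by the same formula to fixed diamonds slightly larger than $W$ and
$W'$, and both marginals of the extension are $\omega$. Let $\xi$ be a vector
representing the extension. Write $1=f_0+g+g(-\,\cdot)$ with $f_0,g\ge0$, where
$g$ is supported in $0<\theta<\pi$ and $f_0$ is supported close to $0$ and
$\pi$. Then
\[
T(f_0)=L_0-T(g)-JT(g)J.
\]
If $T(g)$ is replaced here by $\min(T(g),R)$, the resulting semigroup is
$2$-positive by Lemma \ref{lem:pos} and the Trotter formula. As $R\to\infty$,
these generators are uniformly bounded below and converge on the core
$C^\infty(L_0)$. Choose $C$ independent of $n$ with $T(f_0)+C\ge0$. Then
$S=e^{-a(T(f_0)+C)}$ is a $2$-positive contraction for $a>0$.

Put $\zeta=\zeta_{n,t}$, and let $\zeta'$ be the positive vector which gives
the same state as $\xi$ on the commutant of $\B_n(W)\bar\otimes\B_n(W')$. By
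polar decomposition, both matrices
\[
\begin{pmatrix}\zeta&\pm\xi\\ \pm J\xi&\zeta'\end{pmatrix}
\]
are positive. Pair one of them with the image of the other under $S$. This
gives $\la\zeta,S\zeta\ra+\la\zeta',S\zeta'\ra\ge2\la\xi,S\xi\ra$, and so
\[
\la\zeta,(1-S)\zeta\ra\le2\la\xi,(1-S)\xi\ra=2\omega(1-S)\le2aC.
\]
Letting $a\to0$, we see that $T(f_0)$ has expectation at most $C$ in $\zeta$.
The operators $T(g)$ and $JT(g)J$ have their vacuum distributions in $\zeta$,
with expectation $0$. The form sum of these three operators extends $L_0$ on
$C^\infty(L_0)$, so it equals $L_0$. Hence $\la\zeta,L_0\zeta\ra\le C$.

\emph{Step 3.} Let $t_n\to\infty$. By Step 2, the vector $(\zeta_{n,t_n})$ lies
in the finite energy part of the ultraproduct. By Step 1, it is fixed by
$1\otimes\Lambda$ and $1\otimes\bar\Lambda$. So it is killed by $1\otimes H$,
by (M). Our assumption shows that the distance from $\zeta_{n,t_n}$ to
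$\cH_n\otimes\Omega$ tends to $0$. The first marginal is $\omega$, so
$\|\sigma_{n,t_n}-\omega\otimes\omega\|\to0$. As $t_n$ was arbitrary,
\begin{equation}\label{eq:mix}
\lim_{t\to\infty}\lim_n\|\sigma_{n,t}-\omega\otimes\omega\|=0.
\end{equation}
In the ultraproduct of the $\B_n(W)\bar\otimes\B_n(W')$, let $\sigma_t$ be the
state given by $\zeta_t=(\zeta_{n,t})$, and let $s$ be the support of
$\Omega\otimes\Omega$. We have
$\sigma_{1+t}(s)=\la\zeta_1,(\delta_t\otimes\id)(s)\zeta_1\ra$. Since $\zeta_1$
has finite energy, this does not depend on $t$ by Lemma \ref{lem:supp}. So
\eqref{eq:mix} gives $\sigma_t(s)=1$ for all $t\ge1$.

\emph{Step 4.} For a bounded sequence $A$ from $\B_n(W)$, put
$\iota(A)=(\Delta^{1/4}A_n\Omega)$. By Lemma \ref{lem:pos},
$\sigma_2(A\otimes JAJ)=\|e^{-H}\iota(A)\|^2$. We claim that the map
$e^{-H}\iota$ is compact. Otherwise, taking differences in a subsequence, we
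find uniformly bounded $A^k$ such that $A^k\Omega\to0$ weakly and
$\|e^{-H}\iota(A^k)\|\ge\alpha>0$. We may assume that
$|\la A^j\Omega,A^k\Omega\ra|\le2^{-k}$ for $j<k$. The operators
\[
X_m=\frac1m\sum_{k\le m}A^k\otimes JA^kJ
\]
are uniformly bounded, and $X_m(\Omega\otimes\Omega)\to0$. Hence $X_ms\to0$
strongly, and $\sigma_2(X_m)\to0$ by Step 3. But $\sigma_2(X_m)\ge\alpha^2$.

Thus all $e^{-H}\iota(A)$ lie in a separable closed subspace
$\cH^1\subset\cH^f$, which we may take invariant under both M\"obius groups.
Then $\cH^1$ reduces $H$ and $\Delta$, so it contains $\pf\iota(A)$. For
$\phi\in C_c^\infty(0,\infty)$ it contains
$\phi(\Delta)\Delta^{-1/4}\pf\iota(A)=\phi(\Delta)\pf A\Omega$. Hence it
contains $\pf A\Omega$. These vectors are dense in $\cH^0$ by Lemma
\ref{lem:supp}.
\end{proof}

\begin{thm}\label{count}
If $1<c<3/2$ and $h_*<(c-1)/24$, then the dimensions of the spectral subspaces
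$H_n\le2h_*$ are bounded.
\end{thm}

\begin{proof}
Otherwise we may assume that they tend to infinity. The ultraproduct of these
subspaces is then not separable. By Theorems \ref{gap} and \ref{sep}, it
contains a unit vector $\xi$ orthogonal to $\cH^0$. Both spaces are invariant
under $J$, so we may take $\xi$ real. By Lemma \ref{lem:supp}, $s_W\xi=0$.
Hence $s_W|\xi|=0$, and $|\xi|$ is orthogonal to $\Omega$.

By \eqref{eq:abs}, $\la|\xi|,e^{-tH}|\xi|\ra\ge e^{-2th_*}$ for all $t>0$. So
$|\xi|\in\cH^f$, and the bottom $2h$ of its spectral measure for $H$ satisfies
$\gamma\le2h\le2h_*$. The normalizations $\psi_k$ of $e^{-kH}|\xi|$ are
positive, and $\|(e^{-H}-e^{-2h})\psi_k\|\to0$. A diagonal sequence of positive
representatives gives a unit vector $\psi\in\cP$ with
$e^{-H}\psi=e^{-2h}\psi$. Since $2h<1$ and $L_0-\bar L_0$ is integral, we have
$\psi\in C_h$. But $0<h<(c-1)/24$, which contradicts Theorems \ref{chiral} and
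\ref{nocurrent}.
\end{proof}

\section{The characters and the central charge of $V$}\label{Sect:char}

Let $V$ be a unitary strongly rational vertex operator algebra of central
charge $c$. Let $h_i$ be the lowest weight of $M^i$, $d_i$ the dimension of its
lowest weight space, and $\chi_i$ its character. Write $\chi=\sum\chi_ie_i$
with $e_i$ orthonormal. Then $\chi(\gamma\tau)=\rho(\gamma)\chi(\tau)$, where
$\rho$ is a unitary representation of $SL_2(\Z)$ which factors through some
$SL_2(\Z/N)$ \cite{Zhu,DLN}. With
$u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ we have
$\rho(u(1))e_0=e^{-2\pi ic/24}e_0$.

The following lemma uses the familiar fact that convolution operators are small
in irreducible representations of large dimension.

\begin{lem}\label{lem:orth}
Let $Q=p^k\ge8$ be a prime power exactly dividing the denominator of $c/24$. If
$\gamma\in SL_2(\Z)$ has lower left entry $r\ne0$, then
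\[
|\la e_0,\rho(\gamma)e_0\ra|^2\le(1+|r|^3)(8/Q)^{1/4}.
\]
\end{lem}

\begin{proof}
Let $\Gamma=SL_2(\Z/p^m)$ be the factor of $SL_2(\Z/N)$ at $p$. Let $\Pi$ be the
projection onto the eigenspace of $\{u(x)\}\subset\Gamma$ which contains $e_0$,
and let $\Pi'=\rho(\gamma)\Pi\rho(\gamma)^{-1}$. The left hand side is at most
$\|\Pi\Pi'\Pi\|$. We bound this norm in an irreducible representation of
$\Gamma$ in which $\Pi\ne0$. Its dimension $d$ is at least $Q/8$, since the
diagonal matrices conjugate our character of $\{u(x)\}$ to one distinct
character for each square in $(\Z/Q)^\times$.

The operator $\Pi\Pi'\Pi$ is the average, with coefficients of modulus $1$, of
the elements $g=u(x)\gamma u(y)\gamma^{-1}u(z)$ for $x,y,z\in\Z/p^m$. Choose
$j$ with $p^{j-1}\le(Q/8)^{1/4}<p^j$. The terms with $p^j|y$ contribute at most
$p^{-j}$. If $a$ is the upper left entry of $\gamma$, then
\[
g_{21}=-r^2y,\qquad g_{11}=1-ary-r^2xy,\qquad g_{22}=1+ary-r^2yz.
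\]
So a given $g$ occurs at most $r^6p^{2j-2}$ times among the other terms. These
terms define a function $w$ on $\Gamma$ with $\sum|w|\le1$ and
$|w|\le r^6p^{2j-2-3m}$. By the Plancherel formula, $w$ acts with norm at most
$(|\Gamma|\sum|w|^2/d)^{1/2}\le|r|^3p^{j-1}d^{-1/2}$. Adding the two bounds
proves the lemma.
\end{proof}

Let $\tau=x+iy$, $q=e^{2\pi i\tau}$ and $d\mu=y^{-2}dx\,dy$. Let $\F$ be the
standard fundamental domain and $\eta$ the Dedekind function. For a function
$G$ with the same weight $1/2$ transformation law as $\eta\chi$, set
$\|G\|^2=\int_\F|G|^2y^{1/2}d\mu$. We need the spectral gap in weight $1/2$. On
$\Gamma_1(4M)$ with the theta multiplier, the bottom eigenvalue $3/16$ of the
Laplacian belongs exactly to the holomorphic forms, and the rest of the
spectrum lies in $[15/64,\infty)$. This follows from the Shimura correspondence
and Selberg's bound \cite{Sar,Wa}. If $24|N$, then the components of $G(N\tau)$
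are such forms for $\Gamma_1(N^2)$. The Laplacian minus $3/16$ has the
quadratic form $\|2y\,\partial_{\bar\tau}G\|^2$. Hence, for smooth $G$ with
$\|G\|<\infty$, there is a square integrable holomorphic $g$ with the same
transformation law such that
\begin{equation}\label{eq:selberg}
\|G-g\|^2\le\tfrac{64}3\,\|2y\,\partial_{\bar\tau}G\|^2.
\end{equation}

\begin{thm}\label{main}
For every $c_0<3/2$, only finitely many numbers in $(1,c_0]$ are central
charges of unitary strongly rational vertex operator algebras.
\end{thm}

\begin{proof}
Let $1<c\le c_0$, and put $\nu=(c-1)/24$ and $\mu_i=\nu-h_i$. In this proof
$\sum'$ denotes a sum over the $i$ with $\mu_i>0$; these include $i=0$. The
polar part of $\eta\chi$ is $\sum'd_iq^{-\mu_i}e_i$. Fix a smooth function
$0\le\beta\le1$ which is $0$ on $(0,1]$ and $1$ on $[2,\infty)$. Define
\[
G=\eta\chi-{\sum}'\beta(\mu_iy)\,d_iq^{-\mu_i}e_i
\]
on $\F$, and extend it by the transformation law. Then $G$ is smooth and square
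integrable. Let $g$ be as in \eqref{eq:selberg}. It contains no negative power
of $q$. We bound $\|G-g\|^2$ from below by the polar terms in $1\le y\le2$, and
we substitute $\mu_iy$ for $y$ on the right of \eqref{eq:selberg}. This gives
\begin{equation}\label{eq:polar}
\frac12{\sum}'d_i^2\le\|G-g\|^2\le C_1{\sum}'\mu_i^{1/2}d_i^2
\end{equation}
with an absolute constant $C_1$. Put $\mu_*=(4C_1)^{-2}$. The terms with
$\mu_i<\mu_*$ can be absorbed on the left, so
\begin{equation}\label{eq:deep}
1\le{\sum}'d_i^2\le4C_1\sum_{h_i\le\nu-\mu_*}d_i^2.
\end{equation}
In particular, $c\ge1+24\mu_*$.

Suppose now that $V$ runs through a sequence with distinct central charges in
$(1,c_0]$. We may assume that they converge, and the limit $c_\infty$ lies in
$(1,3/2)$. Apply Theorem \ref{count} to the full nets on the spaces
\eqref{eq:LR}, with $h_*=(c_\infty-1)/24-\mu_*/2$. It shows that the right hand
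side of \eqref{eq:deep} is bounded along the sequence. By \eqref{eq:polar} and
\eqref{eq:deep}, $\sum'd_i^2$ and $\|G-g\|$ are bounded too.

The function $\chi^\circ=\chi-g/\eta$ is holomorphic and transforms under
$\rho$. The function $w=|\eta|^{2c}y^{c/2}$ is invariant under $SL_2(\Z)$. We
claim that
\begin{equation}\label{eq:bounded}
\int_\F|\chi^\circ|^2w\,d\mu\le C_2
\end{equation}
along the sequence. Write $\eta\chi^\circ=(G-g)+(\eta\chi-G)$. The first term
gives a bounded contribution, since $|\eta|^2y^{1/2}$ is bounded. For the
second term, $|\eta\chi-G|^2|\eta|^{2c-2}$ is at most a constant times
$\sum'd_i^2$ on $\F$, and $\int_1^\infty y^{c_0/2-2}dy$ is finite. This proves
\eqref{eq:bounded}.

Fix $y_0>0$. Modulo the stabilizer $\Gamma_\infty$ of $\infty$, the region
$y\ge y_0$ is covered by finitely many sets $\gamma\F$, with the $\gamma$ in
distinct cosets $\Gamma_\infty\gamma$. The denominators of $c/24$ tend to
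infinity along the sequence, and so do their largest prime power divisors. By
Lemma \ref{lem:orth}, the Gram matrix of the vectors $\rho(\gamma)^{-1}e_0$
tends to the identity. Since
$\chi_0^\circ(\gamma\tau)=\la\rho(\gamma)^{-1}e_0,\chi^\circ(\tau)\ra$, we
eventually have $\sum_\gamma|\chi_0^\circ(\gamma\tau)|^2\le2|\chi^\circ(\tau)|^2$,
and so
\[
\int_{y_0}^\infty\!\int_0^1|\eta^c\chi_0^\circ|^2\,y^{c/2-2}\,dx\,dy\le2C_2.
\]
On the other hand, $\eta^c\chi_0^\circ$ is a power series in $q$ with constant
term $1$. So the left hand side is at least $\int_{y_0}^\infty y^{c/2-2}dy$.
Hence $\int_{y_0}^\infty y^{c_\infty/2-2}dy\le2C_2$ for every $y_0>0$. This is
impossible, because $c_\infty<2$.
\end{proof}

\begin{rmk}
By Theorem \ref{main} and \cite{FQS}, the set of central charges of unitary
strongly rational vertex operator algebras in $[0,3/2)$ is well ordered, and
its limit points are exactly $1$ and $3/2$.
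\end{rmk}

\begin{rmk}
The proof uses ultraproducts and gives no list of the central charges. In
particular, it does not decide whether the parafermion value $8/7$ is the first
term of the new series.
\end{rmk}

\end{document}
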